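\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremAlphabet}{Theorem}
\renewcommand{\thetheoremAlphabet}{\Alph{theoremAlphabet}}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\Thin}{\operatorname{Thin}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Geometry of the normalized Gromov product]
{Geometry of the normalized Gromov product: Sublinear rigidity of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mappings which preserve and reflect the condition that the normalized Gromov product of two divergent sequences tends to $1$. This class is defined without constants, and it contains all quasi-isometric embeddings, quasisymmetric embeddings and sublinear bi-Lipschitz equivalences. We prove that every such mapping from a Teichm\"uller space of finite complex dimension at least two to one of no larger dimension is at sublinear distance from a surjective isometry. The rigidity is stable. In particular, a mapping which is bi-Lipschitz up to a sublinear, or small linear, additive error differs from an isometry by at most the order of that error. Bounded errors give the quasi-isometric rigidity of Eskin--Masur--Rafi and Bowditch, which is not used in the proof.
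\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
In a metric space $(X,d)$ with base point $x_0$, write $|x|=d(x_0,x)$ and let
$$
\langle x\,|\,y\rangle=\tfrac12\bigl(|x|+|y|-d(x,y)\bigr)
$$
be the Gromov product. Miyachi \cite{Miy} looked for a qualitative substitute for quasi-isometries in terms of this product. He introduced asymptotically conservative mappings, which preserve and reflect the divergence of the Gromov product, and proved that the invertible ones on Teichm\"uller space agree with isometries at infinity.

A quasi-isometry of a metric space need not be asymptotically conservative, so that theorem does not yield quasi-isometric rigidity. The latter was proved by Eskin, Masur and Rafi \cite{EMR} and by Bowditch \cite{Bow}: in complex dimension at least two, every cobounded quasi-isometry of Teichm\"uller space is at bounded distance from an isometry.

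It is natural to ask for a qualitative condition which every quasi-isometry satisfies for formal reasons, and which still forces rigidity. We show that such a condition is obtained by normalizing the Gromov product. It retains only the information of which pairs of points are at a distance negligible in comparison with their distance from the base point.

\subsection{Definitions}
The \emph{normalized Gromov product} and its complement are
$$
\nu(x,y)=\frac{2\langle x\,|\,y\rangle}{|x|+|y|},
\qquad
\theta(x,y)=1-\nu(x,y)=\frac{d(x,y)}{|x|+|y|}.
$$
Both take values in $[0,1]$. A sequence $\{x_n\}$ is \emph{divergent} if $|x_n|\to\infty$. Two divergent sequences are \emph{tangent} if $\nu(x_n,y_n)\to1$, or equivalently $d(x_n,y_n)=o(|x_n|)$.

A mapping $\omega\colon X\to Y$ is \emph{proper} if it sends divergent sequences to divergent sequences. We call a proper mapping \emph{sublinearly conservative} if two divergent sequences are tangent exactly when their images are tangent. No continuity or surjectivity is required, and no comparison between $|x|$ and $|\omega x|$ is assumed.

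We also measure the failure of this condition. A \emph{modulus} is a continuous non-decreasing function $\eta\colon[0,\infty)\to[0,\infty)$ with $\eta(0)=0$. The \emph{defect} of a proper mapping is
$$
\df_\eta(\omega)=\limsup_{|x|,|y|\to\infty}
\max\bigl\{\theta(\omega x,\omega y)-\eta(\theta(x,y)),\
\theta(x,y)-\eta(\theta(\omega x,\omega y))\bigr\}.
$$
For two mappings $\omega,\psi\colon X\to Y$, put
$$
\Delta(\omega,\psi)=\limsup_{|x|\to\infty}\frac{d(\omega x,\psi x)}{|x|}.
$$
They are \emph{sublinearly close} if $\Delta(\omega,\psi)=0$.

\subsection{Results}
Let $S$ be a connected orientable hyperbolic surface of genus $g$ with $p$ punctures, and let $\cx(S)=3g-3+p$. We equip its Teichm\"uller space $\T(S)$ with the Teichm\"uller distance. In the three theorems below we assume
\begin{equation}\label{eq:cx}
\cx(S)\ge2\quad\text{and}\quad\cx(S')\le\cx(S).
\end{equation}
Isometries are always surjective.

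\subsubsection*{Rigidity theorem}
The main result is the following.

\begin{theoremAlphabet}[Rigidity]\label{thm:A}
A mapping $\T(S)\to\T(S')$ is sublinearly conservative if and only if it is sublinearly close to an isometry. The isometry is unique.
\end{theoremAlphabet}

Thus the tangency relation alone determines Teichm\"uller space, including the scale of its metric. In contrast, on Euclidean space the stretch $x\mapsto|x|x$ and the cone over any homeomorphism of the unit sphere are sublinearly conservative. We deduce Theorem \ref{thm:A} from a stable version.

\begin{theoremAlphabet}[Stability]\label{thm:B}
For every modulus $\eta$ and every $\varepsilon>0$ there is $\delta=\delta(S,\eta,\varepsilon)>0$ with the following property. If $\omega\colon\T(S)\to\T(S')$ is proper and $\df_\eta(\omega)<\delta$, then $\Delta(\omega,\Phi)<\varepsilon$ for some isometry $\Phi\colon\T(S)\to\T(S')$.
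\end{theoremAlphabet}

\subsubsection*{Quasi-isometries with unbounded error}
Let $K\ge2$, and let $u\colon[0,\infty)\to[1,\infty)$ be non-decreasing with $u(2r)\le Ku(r)$. We call $\omega$ a \emph{$(K,u)$-embedding} if for all $x,y$
$$
K^{-1}d(x,y)-u(|x|+|y|)\le d(\omega x,\omega y)\le Kd(x,y)+u(|x|+|y|).
$$

\begin{theoremAlphabet}[Optimal error]\label{thm:C}
For every $K\ge2$ there are $\delta,C>0$, depending only on $S$ and $K$, with the following property. If $\limsup_{r\to\infty}u(r)/r\le\delta$ and $\omega\colon\T(S)\to\T(S')$ is a $(K,u)$-embedding, then there is an isometry $\Phi$ with
$$
\limsup_{|x|\to\infty}\frac{d(\omega x,\Phi x)}{u(|x|)}\le C.
$$
\end{theoremAlphabet}

The order of the bound is optimal, since a perturbation of an isometry by at most $u(|x|)/2$ is a $(K,u)$-embedding. Some restriction on $\delta$ is needed, since constant mappings are $(K,u)$-embeddings for $u(r)=r+1$. Neither condition in \eqref{eq:cx} can be dropped: the hyperbolic plane has many quasi-isometries, and coverings give isometric embeddings into larger Teichm\"uller spaces.

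\begin{corollary}[Sublinear equivalences]\label{cor:group}
Suppose $\cx(S)\ge2$. Modulo sublinear closeness, the sublinearly conservative self-mappings of $\T(S)$ form a group under composition, isomorphic to ${\rm Isom}(\T(S))$. The same holds for the sublinear bi-Lipschitz self-equivalences in the sense of Cornulier \cite{Cor}.
\end{corollary}

\begin{corollary}[Sparse subsets]\label{cor:sparse}
Assume \eqref{eq:cx}. Let $u(r)=o(r)$ be as above, and let $A\subset\T(S)$ satisfy $d(x,A)\le u(|x|)$ for all $x\in\T(S)$. For every quasi-isometric embedding $\omega\colon A\to\T(S')$ there is an isometry $\Phi$ with $d(\omega x,\Phi x)=O(u(|x|))$ on $A$.
\end{corollary}

\subsubsection*{Relation to earlier work}
For constant $u$, Theorem \ref{thm:C} puts every quasi-isometric embedding at bounded distance from an isometry. This contains the rigidity statement of \cite{EMR,Bow} recalled above. Theorem \ref{thm:A} does not contain Miyachi's theorem, whose hypothesis is of a different kind.

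Tangency is the relation underlying the sublinear coarse structure of Dranishnikov and Smith \cite{DS}. Cornulier's equivalences have been studied for symmetric spaces and lattices by Pallier \cite{Pal} and Grayevsky \cite{Gra}. Gr\"utzner \cite{Gru} considers a related class defined by cross-ratios, and Li, Yu and Zheng \cite{LYZ} prove rigidity for random subsets of products of trees. We know of no earlier rigidity theorem for Teichm\"uller space which allows sublinear errors.

The rank function and the maximal cusps used below come from \cite{EMR}. The approach through products of trees in asymptotic cones is that of \cite{Bow}, and the use of local homology goes back to \cite{KL,KKL}. Here we identify the rank at every point as the lowest degree of non-zero local homology. This lets us recognize cusps from the topology of a single component of a punctured cone, which is all that our mappings preserve. We then recover the scale, and every point of the cone, from the incidences of cusps. We need neither a distance formula nor coarse differentiation.

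\subsection{Plan of this paper}
In \S\ref{sec:comparison} we compare the classes of mappings defined above, and in \S\ref{sec:teich} we state the facts from Teichm\"uller theory which we use. In \S\ref{sec:surj} we construct approximate inverses. In \S\ref{sec:cones} we describe the asymptotic cones, and in \S\ref{sec:action} we obtain an isomorphism of complexes of curves. The theorems and corollaries are proved in \S\ref{sec:rigidity}. The Appendix treats products of trees.

\section{Comparison with the coarse geometry}\label{sec:comparison}

Moving a base point changes $\theta(x,y)$ by $O(1/(|x|+|y|))$. Hence tangency, $\Delta$ and the defect of a proper mapping do not depend on base points. In particular, composition with isometries does not change the defect. We shall often use that
\begin{equation}\label{eq:ratio}
\theta(x,y)\le1/3\quad\Longrightarrow\quad |x|/2\le|y|\le2|x|.
\end{equation}

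\begin{proposition}[Vanishing defect]\label{prop:defect}
A proper mapping $\omega$ is sublinearly conservative if and only if $\df_\eta(\omega)=0$ for some modulus $\eta$.
\end{proposition}

\begin{proof}
The ``if'' part is immediate. Conversely, let $m(x,y)$ and $m^*(x,y)$ be the smaller and the larger of $\theta(x,y)$ and $\theta(\omega x,\omega y)$. For $t>0$ put
$$
\eta_0(t)=\lim_{R\to\infty}\sup\{m^*(x,y)\mid |x|,|y|\ge R,\ m(x,y)\le t\}.
$$
This function is bounded and non-decreasing. It tends to $0$ as $t\to0$, since otherwise there are divergent sequences with $m\to0$ and $m^*\not\to0$. Choose a modulus $\eta\ge\eta_0$. Along divergent sequences with $m\to t$ we have $\limsup m^*\le\eta(t')$ for all $t'>t$, and hence $\limsup(m^*-\eta(m))\le0$. Thus $\df_\eta(\omega)=0$.
\end{proof}

\begin{proposition}[Defect of embeddings]\label{prop:Ku}
Let $\omega$ be a $(K,u)$-embedding with $\limsup u(r)/r\le\delta\le1/(4K)$. Then $\omega$ is proper, and $\df_\eta(\omega)\le2K\delta$ for $\eta(t)=2K^2t$.
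\end{proposition}

\begin{proof}
Taking $y=x_0$ gives $|x|/(2K)\le|\omega x|\le2K|x|$ for large $|x|$. With $r=|x|+|y|$, it follows for large $|x|,|y|$ that
$$
\theta(\omega x,\omega y)\le2K^2\theta(x,y)+2K\frac{u(r)}r,
\qquad
\theta(x,y)\le2K^2\theta(\omega x,\omega y)+K\frac{u(r)}r. \qedhere
$$
\end{proof}

So quasi-isometric embeddings and sublinear bi-Lipschitz equivalences are sublinearly conservative. Quasisymmetric embeddings are too, since they control the ratio $d(x,y)/d(x,x_0)$ in both directions.

\section{Teichm\"uller theory}\label{sec:teich}

We refer to \cite{FM} for the standard facts in this section.

\subsection{Geodesics and short curves}
By Teichm\"uller's theorem, for each $x\in\T(S)$ there is a homeomorphism from a normed space of real dimension $2\cx(S)$ onto $\T(S)$ which sends $0$ to $x$ and is isometric on every line through $0$. We call it the \emph{exponential map} at $x$.

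A \emph{curve} is the isotopy class of an essential non-peripheral simple closed curve. Let $\ell_x(\alpha)$ be its hyperbolic length at $x$. Every $x$ has a \emph{Bers decomposition}, that is, a pants decomposition whose lengths are bounded in terms of $S$. Fix $\epsilon_0>0$ so small that Theorem \ref{thm:product} below holds for the finitely many topological types which occur, and that $\epsilon_0$ is less than the systoles of the base points. By the collar lemma we may also assume that a curve of length at most $\epsilon_0$ belongs to every Bers decomposition. Put
$$
\tau_\alpha(x)=\max\Bigl\{0,\ \frac12\log\frac{\epsilon_0}{\ell_x(\alpha)}\Bigr\}.
$$
By Wolpert's inequality, $\tau_\alpha$ is $1$-Lipschitz. In particular $\tau_\alpha(x)\le|x|$. For a multicurve $\sigma$, let $\Thin(\sigma)$ be the set where all curves of $\sigma$ have length at most $\epsilon_0$. For distinct pants decompositions these sets are disjoint.

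\subsection{Product regions}
Let $H_\alpha$ be the upper half-plane with the metric $|dz|/(2\,{\rm Im}\,z)$. Extend $\sigma$ to a pants decomposition $P$. Fenchel--Nielsen coordinates for $P$ give a homeomorphism
\begin{equation}\label{eq:FN}
\T(S)\longrightarrow\prod_{\alpha\in\sigma}H_\alpha\times\prod_Y\T(Y),
\end{equation}
where $Y$ runs over the components of $S-\sigma$ with $\cx(Y)\ge1$. The $H_\alpha$-coordinate has the normalized twist as real part and $1/\ell_x(\alpha)$ as imaginary part. The $\T(Y)$-coordinate keeps the lengths and twists of the curves of $P$ inside $Y$. We say that these coordinates are \emph{adapted to $P$}. They identify $\Thin(\sigma)$ with the product of the horoballs $\{{\rm Im}\,z\ge1/\epsilon_0\}$ and the spaces $\T(Y)$. The function $\tau_\alpha$ is the depth in the horoball.

\begin{theorem}[Minsky, Theorem 6.1 of \cite{Min1}]\label{thm:product}
Give the product in \eqref{eq:FN} the supremum metric. For sufficiently small $\epsilon_0$, the restriction of \eqref{eq:FN} to $\Thin(\sigma)$ changes distances by at most an additive constant $C_0=C_0(S,\epsilon_0)$.
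\end{theorem}

For $x\in\Thin(P)$, the \emph{vertical ray} $x(t)$, $t\ge0$, multiplies all lengths of $P$ by $e^{-2t}$ and keeps the normalized twists. Then
\begin{equation}\label{eq:vertical}
\tau_\alpha(x(t))=\tau_\alpha(x)+t\quad(\alpha\in P),\qquad d(x,x(t))\le t+C_0.
\end{equation}
Hence $\tau_\alpha(x(t))/|x(t)|\to1$. For two vertical rays in $\Thin(P)$, the points $x(t)$ and $y(t)$ are joined by a path whose diameter is bounded independently of $t$.

\begin{lemma}[Bounded pants decompositions]\label{lem:bounded}
Suppose all curves of $P$ have length at most $L$ at $x$. There is $C=C(S,L)$ such that $d(x,\Thin(P))\le C$, and such that $x$ is within $\max_{\alpha\in P}\tau_\alpha(x)+C$ of the mapping class group orbit of a fixed point of $\T(S)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:product} to $\sigma=\{\alpha\in P\mid\ell_x(\alpha)\le\epsilon_0\}$. In $\prod\T(Y)$, the set where the curves of $P-\sigma$ have lengths in $[\epsilon_0,L]$ is compact modulo Dehn twists. So these lengths can be changed to $\epsilon_0$ at bounded cost, which gives the first assertion. Next move each $H_\alpha$-coordinate vertically to the boundary of its horoball. All lengths of $P$ are now $\epsilon_0$, and such surfaces form a compact subset of moduli space.
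\end{proof}

\subsection{Contraction and the complex of curves}

\begin{theorem}[Minsky, Contraction Theorem of \cite{Min2}]\label{thm:contraction}
Let $A$ be a Teichm\"uller geodesic with precompact image in moduli space, such as a pseudo-Anosov axis. There is $b$ such that the nearest point projection to $A$ of any ball disjoint from $A$ has diameter at most $b$.
\end{theorem}

\begin{convention}
The Teichm\"uller spaces of types $(1,2)$ and $(2,0)$ are isometric to those of types $(0,5)$ and $(0,6)$. We therefore assume that neither $S$ nor $S'$ has type $(1,2)$ or $(2,0)$.
\end{convention}

\begin{theorem}[Ivanov \cite{Iva}, Korkmaz \cite{Kor}, Luo \cite{Luo}]\label{thm:IKL}
If $\cx(S)\ge2$, every isomorphism between the complexes of curves of $S$ and $S'$ is induced by a homeomorphism $S\to S'$.
\end{theorem}

This form combines the main theorem and Lemma 2.1 of \cite{Luo}. Under the same assumptions, every isometry of $\T(S)$ is induced by a homeomorphism of $S$, by the theorem of Royden and Earle--Kra (see \cite{Iva2}).

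\begin{lemma}[Separation of isometries]\label{lem:unique}
Suppose $\cx(S)\ge2$. If two isometries $\T(S)\to\T(S')$ satisfy $\Delta(\Phi_1,\Phi_2)<1$, they coincide.
\end{lemma}

\begin{proof}
Let the homeomorphism $f$ induce $\Psi=\Phi_2^{-1}\Phi_1$. Far along a vertical ray in $\Thin(P)$ we have $d(\Psi x,x)<\tau_\alpha(x)$ for all $\alpha\in P$. Then $\Psi x\in\Thin(P)\cap\Thin(f(P))$, so $f(P)=P$. A curve is the intersection of the pants decompositions containing it. Hence $f$ fixes every curve, and $\Psi$ is the identity.
\end{proof}

\section{Asymptotic surjectivity}\label{sec:surj}

From now on we assume \eqref{eq:cx} and put $\xi=\cx(S)$ and $M=2\xi+1$. Balls $B(x,r)$ are closed. The first lemma adapts the classical proof of invariance of domain from the Borsuk--Ulam theorem.

\begin{lemma}[Invariance of domain]\label{lem:domain}
Let $\omega\colon\T(S)\to\T(S')$ be a mapping, $B=B(x,r)$ with $r>0$, and $b\ge4Ma>0$. Suppose that for $y,z\in B$,
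$$
d(y,z)\le1\ \Rightarrow\ d(\omega y,\omega z)\le a,
\qquad
d(y,z)=r\ \Rightarrow\ d(\omega y,\omega z)>b.
$$
Then $\cx(S')=\xi$, and every point of $B(\omega x,b/2)$ is within $Ma$ of a point of $\omega(B)$.
\end{lemma}

\begin{proof}
Triangulate $B$ by simplices of diameter at most $1$, and order the vertices. Let $F=\omega$ on the vertices. Extend $F$ inductively over each simplex by geodesic coning from its first vertex $v$. A $k$-simplex is mapped into $B(\omega v,ka)$. So $F$ is continuous and within $Ma$ of $\omega$.

Identify both spaces with vector spaces by the exponential maps at $x$ and $F(x)$. For $y\in\partial B$ and $0\le t\le1$, put
$$
G_t(y)=F\Bigl(\frac{y}{1+t}\Bigr)-F\Bigl(\frac{-ty}{1+t}\Bigr).
$$
The two arguments are at Teichm\"uller distance $r$, and $b>2Ma$. Hence $G_t(y)\ne0$. We have $G_0=F|_{\partial B}$, and $G_1$ is odd. By the Borsuk--Ulam theorem, $\cx(S')=\xi$ and $F|_{\partial B}$ has odd degree about $F(x)$. The connected set $B(\omega x,b/2)$ contains $F(x)$ and misses $F(\partial B)$. It is therefore contained in $F(B)$.
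\end{proof}

\begin{proposition}[Approximate inverses]\label{prop:inverse}
Let $\omega_n\colon\T(S)\to\T(S')$ be proper with $\df_\eta(\omega_n)\to0$. Then $\cx(S')=\xi$. Moreover, for large $n$ there are proper mappings $\omega'_n\colon\T(S')\to\T(S)$ such that
$$
\df_\eta(\omega'_n),\qquad
\limsup_{|x|\to\infty}\theta(\omega'_n\omega_nx,x),\qquad
\limsup_{|y|\to\infty}\theta(\omega_n\omega'_ny,y)
$$
all tend to $0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Choose $\lambda\in(0,1/2)$ with $\eta(\lambda)\le1/6$, and $\mu\in(0,1)$ with $\eta(\mu)<\lambda/6$. Let $\omega$ be proper with $\df_\eta(\omega)<\delta$, where $\delta\le\lambda/6$ and $\varepsilon:=16M\delta\le\mu/4$. There is $R>0$ such that for $|x|,|y|\ge R$,
\begin{equation}\label{eq:control}
\theta(\omega x,\omega y)\le\eta(\theta(x,y))+\delta,
\qquad
\theta(x,y)\le\eta(\theta(\omega x,\omega y))+\delta.
\end{equation}
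If also $\theta(x,y)\le\lambda$, then $|\omega x|/2\le|\omega y|\le2|\omega x|$ by \eqref{eq:ratio}. In particular, $\omega$ is bounded on compact subsets of $\{|x|\ge R\}$.

Take $R_1\ge2R$ with $\eta(1/R_1)\le\delta$, and let $|x|\ge R_1$. For $y,z\in B(x,\lambda|x|)$ we have
$$
\frac{d(y,z)}{3|x|}\le\theta(y,z)\le\frac{d(y,z)}{|x|}.
$$
By \eqref{eq:control}, Lemma \ref{lem:domain} applies with $r=\lambda|x|$, $a=8\delta|\omega x|$ and $b=\mu|\omega x|$. Thus $\cx(S')=\xi$. Say that $z$ \emph{reaches} $y\in\T(S')$ if $|z|\ge R$ and $d(y,\omega z)\le\varepsilon|\omega z|$. The lemma shows that every point of $B(\omega x,\mu|\omega x|/2)$ is reached.

If $z$ reaches $y$, then $|y|/2\le|\omega z|\le2|y|$, so $|z|\to\infty$ as $|y|\to\infty$. Hence there is $R'$ such that $|z|\ge R_1$ and $\mu|\omega z|\ge4$ whenever $z$ reaches a point $y$ with $|y|\ge R'$. In that case $B(y,1)\subset B(\omega z,\mu|\omega z|/2)$, so all of $B(y,1)$ is reached. The set $\{|y|\ge R'\}$ is connected, and it contains a reached point because $\omega$ is proper. So each of its points $y$ is reached by some $z=:\omega'y$. Define $\omega'$ arbitrarily elsewhere.

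The mapping $\omega'$ is proper, and $d(\omega\omega'y,y)\le2\varepsilon|y|$ for $|y|\ge R'$. It follows that
$$
|\theta(\omega\omega'y_1,\omega\omega'y_2)-\theta(y_1,y_2)|\le8\varepsilon
\qquad(|y_1|,|y_2|\ge R').
$$
By \eqref{eq:control} and the uniform continuity of $\eta$ on $[0,1]$, the defect of $\omega'$ is bounded by a quantity which tends to $0$ with $\delta$. Finally, \eqref{eq:control} gives $\theta(\omega'\omega x,x)\le\eta(2\varepsilon)+\delta$ for large $|x|$. Apply this to each $\omega_n$ with $n$ large.
\end{proof}

\section{Structure of the asymptotic cones}\label{sec:cones}

\subsection{Charts and cusps}
Fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$ and the words ``almost every $n$'' now refer to it. For $p_n\in\T(S)$ and $s_n\to\infty$, the \emph{asymptotic cone} $\X$ consists of the sequences $(x_n)$ with $\lim d(p_n,x_n)/s_n<\infty$. Its distance is $\lim d(x_n,y_n)/s_n$, and sequences at distance zero are identified. It is a complete geodesic space. We call it \emph{centered} if $p_n=x_0$, and then write $o$ for its base point.

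\begin{convention}
When we work in a cone, curves, multicurves and subsurfaces are sequences of such objects, identified if they agree for almost every $n$.
\end{convention}

For a curve $\alpha$ and $x\in\X$, put
$$
t_\alpha(x)=\lim\tau_{\alpha_n}(x_n)/s_n\in[0,\infty],
\qquad
\sigma(x)=\{\alpha\mid t_\alpha(x)>0\}.
$$
The set $\sigma(x)$ is a multicurve contained in any Bers decomposition of $(x_n)$. In a centered cone, $t_\alpha$ is finite and $\sigma(o)=\emptyset$.

For a multicurve $\sigma$, the set $V_\sigma=\{x\mid\sigma\subset\sigma(x)\}$ is open. If it is non-empty, Theorem \ref{thm:product} gives for each pants decomposition $P\supset\sigma$ an isometry
\begin{equation}\label{eq:chart}
V_\sigma\cong\prod_{\alpha\in\sigma}B_\alpha\times\prod_YZ_Y,
\end{equation}
the \emph{chart adapted to $P$}. Here $Z_Y$ is an asymptotic cone of $\T(Y)$, and $B_\alpha$ is the unbounded convex open set of points of positive depth in an asymptotic cone of $H_\alpha$. In particular $V_\sigma$ is connected.

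Call an $\mathbb R$-tree \emph{bushy} if the complement of every point has at least four components. Asymptotic cones of the hyperbolic plane and their connected open subsets are bushy trees. So $B_\alpha$ is a bushy tree, and so is $Z_Y$ when $\cx(Y)=1$.

In a centered cone, each point of $B_\alpha$ has three \emph{descending segments}. They leave the point in different directions and stay in $B_\alpha$ until their endpoints, which are represented on the boundary of the horoball. Indeed, from $a+ib\in H_\alpha$ follow the geodesics towards the real points $a-b$, $a$ and $a+b$.

A \emph{cusp} is a non-empty set $V_P$, where $P$ is a pants decomposition. Distinct cusps are disjoint.

\begin{lemma}[Density of cusps]\label{lem:dense}
If the curves of $P_n$ have uniformly bounded lengths at $x_n$, then $x=(x_n)$ is in the closure of $V_P$. In particular, the union of the cusps is dense in $\X$.
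\end{lemma}

\begin{proof}
By Lemma \ref{lem:bounded} we may assume $x_n\in\Thin(P_n)$. For every $a>0$, the point $(x_n(as_n))$ lies in $V_P$ and is within $a$ of $x$, by \eqref{eq:vertical}.
\end{proof}

\subsection{Rank and local homology}
Following \cite{EMR}, define the \emph{rank} $\rk(x)$ to be the number of factors in \eqref{eq:chart} for $\sigma=\sigma(x)$. Since $\xi=\#\sigma+\sum_Y\cx(Y)$, we have $\rk(x)\le\xi$. Equality holds exactly when every component of $S-\sigma(x)$ has complexity at most $1$. We then call $x$ \emph{regular}, and otherwise \emph{singular}. Homology is singular homology with coefficients in $\mathbb Z/2$.

\begin{proposition}[Topological invariance of the rank]\label{prop:rank}
The rank of $x$ is the least $k$ with $H_k(\X,\X-\{x\})\ne0$.
\end{proposition}

\begin{proof}
Use the chart of $V_{\sigma(x)}$ adapted to a Bers decomposition of $(x_n)$. We first show that each coordinate of $x$ disconnects its factor. This is clear for $B_\alpha$.

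Let $z$ be the $Z_Y$-coordinate. The curves of the Bers decomposition inside $Y$ have depth $o(s_n)$. By Lemma \ref{lem:bounded}, $z$ is represented by points on translates $A_n$ of one pseudo-Anosov axis in $\T(Y)$. These axes converge to a line $A\subset Z_Y$ through $z$. By Theorem \ref{thm:contraction}, the nearest point projections converge to a retraction $p\colon Z_Y\to A$ which is locally constant off $A$. It is continuous along $A$ because $d(y,p(y))=d(y,A)$. Let $A_\pm$ be the components of $A-\{z\}$. Then $Z_Y-\{z\}$ is the disjoint union of the open sets $p^{-1}(A_+)$, $p^{-1}(A_-)$ and $p^{-1}(z)-\{z\}$. So it is disconnected.

Thus, for each factor $Z$ with coordinate $z$, the path connectedness of $Z$ gives $H_0(Z,Z-\{z\})=0$, and $H_1(Z,Z-\{z\})$ maps onto $\tilde H_0(Z-\{z\})\ne0$. The assertion follows from excision and the K\"unneth formula, which applies since complements of points are open.
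\end{proof}

\subsection{Leaves}
The regular set is the union of the charts \eqref{eq:chart} which are products of $\xi$ bushy trees. A homeomorphism between open subsets of cones of complexity $\xi$ preserves regularity, by Proposition \ref{prop:rank}. By Theorem \ref{thm:trees} in the Appendix, near a regular point it is a product map up to a permutation of the factors. The same holds for changes of charts.

A \emph{leaf path} is a continuous injection of $[0,1)$ into the regular set along which, locally, only one coordinate in a product of $\xi$ trees varies. This notion is therefore independent of charts and invariant under such homeomorphisms.

Let $V_P$ be a cusp, $\beta\in P$ and $Q=P-\{\beta\}$. Exactly one component of $S-Q$ is not a pair of pants, and it has complexity $1$. Denote its factor by $Z_Q$. The charts adapted to $P$ identify $B_\beta$ with the subset $\{t_\beta>0\}$ of $Z_Q$, so that
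\begin{equation}\label{eq:panel}
V_P=\prod_{\alpha\in Q}B_\alpha\times B_\beta\ \subset\ \prod_{\alpha\in Q}B_\alpha\times Z_Q=V_Q.
\end{equation}
For $x\in V_P$, the \emph{leaf} $L_\beta(x)$ is the copy of $Z_Q$ through $x$. It consists of regular points. It is complete, hence closed in $\X$.

\begin{lemma}[Continuation along leaves]\label{lem:leaf}
Let $x\in V_P$.
\begin{enumerate}
\item Every leaf path starting at $x$ stays in one of the leaves $L_\beta(x)$.
\item Let $h$ be a homeomorphism between open subsets of cones of complexity $\xi$. Suppose its domain contains $L_\beta(x)$, and $h(x)$ lies in a cusp $V'_{P'}$. Then $h(L_\beta(x))\subset L_{\beta'}(h(x))$, where $\beta'\in P'$ labels the factor to which $h$ sends $B_\beta$ near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_\beta$ be the coordinate in which the path starts. Since $L_\beta(x)$ is closed, it suffices to show that a path which lies in it on $[0,t]$, $t>0$, stays in it a little longer. Near time $t$ only one coordinate of $V_Q$ varies. By injectivity, the $Z_Q$-coordinate varies just before $t$. So it is the only one varying just after $t$. This proves (1). For (2), apply this argument to the images of the arcs in $L_\beta(x)$ starting at $x$.
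\end{proof}

\subsection{Homeomorphisms of punctured cones}
Two pants decompositions are \emph{adjacent} if they share exactly $\xi-1$ curves. In a centered cone, a non-empty $V_\sigma$ with $\sigma\ne\emptyset$ is connected and misses $o$. In particular, since $\xi\ge2$, cusps of adjacent pants decompositions lie in the same component of $\X-\{o\}$.

\begin{proposition}[Recognition of cusps]\label{prop:cusps}
Let $\X,\X'$ be centered cones of $\T(S),\T(S')$, where $\cx(S')=\xi$. Let $h\colon W\to W'$ be a homeomorphism between components of $\X-\{o\}$ and $\X'-\{o'\}$.
\begin{enumerate}
\item $h$ maps each cusp $V_P\subset W$ onto a cusp $V'_{P'}$, and all cusps in $W'$ arise in this way. On $V_P$ it is a product map with respect to a bijection $\pi_P\colon P\to P'$.
\item Let $\beta\in P$, $Q=P-\{\beta\}$ and $Q'=\pi_P(Q)$. Then $h(V_Q)\subset V'_{Q'}$. On $V_Q$ it is a product map sending $Z_Q$ to $Z'_{Q'}$, and $B_\alpha$ to $B'_{\pi_P(\alpha)}$ for $\alpha\in Q$.
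\item If $V_{P_1}$ is a cusp with $P\cap P_1=Q$, then $P'\cap P_1'=Q'$ and $\pi_{P_1}=\pi_P$ on $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We claim that a regular point $x\in W$ lies in a cusp if and only if no leaf path from $x$ converges to a singular point of $W$. The ``only if'' part follows from Lemma \ref{lem:leaf}, since leaves are closed and regular.

Suppose $x$ is regular and lies in no cusp. Then $S-\sigma(x)$ has a component $U$ of complexity $1$. Since $\xi\ge2$, some $\alpha\in\sigma(x)$ borders $U$. In the chart adapted to a Bers decomposition of $(x_n)$, move the $B_\alpha$-coordinate along a descending segment and fix the others. By Theorem \ref{thm:product} this is a leaf path converging to a point $e$. The lengths of the Bers decomposition remain bounded, and only that of $\alpha$ changes. Hence $\sigma(e)=\sigma(x)-\{\alpha\}$. The component of $S-\sigma(e)$ containing $U$ and $\alpha$ has complexity at least $2$, so $e$ is singular. The three descending segments give distinct endpoints, so we can choose $e\ne o$. Then $e\in W$, and the claim follows.

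Therefore $h$ maps the union of the cusps in $W$ onto the union of those in $W'$. The cusps are the components of these unions. Theorem \ref{thm:trees} gives $\pi_P$.

(2) By \eqref{eq:panel}, $V_Q$ is the union of the leaves $L_\beta(x)$ with $x\in V_P$. So $h(V_Q)\subset V'_{Q'}$ by Lemma \ref{lem:leaf}. By Theorem \ref{thm:trees}, $h|_{V_Q}$ is a product map, and its permutation can be read off on $V_P$.

(3) By (2), $V'_{P_1'}\subset V'_{Q'}$, so $Q'\subset P_1'$. Also $P_1'\ne P'$ by (1). On $V_{P_1}$, the change from the chart adapted to $P_1$ to the chart \eqref{eq:panel} is a product map. For $\alpha\in Q$ it matches the two factors labelled $\alpha$, because in both charts $t_\alpha$ is a non-constant function of that factor alone. The same holds in $\X'$. Now (2) gives $\pi_{P_1}=\pi_P$ on $Q$.
\end{proof}

The next lemma locates a point of a cusp by means of the adjacent cusps. In the situation of \eqref{eq:panel}, for a cusp $V_{P_1}$ with $P_1\supset Q$, let $E(P_1)$ be its projection to $Z_Q$. This set is connected.

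\begin{lemma}[Three adjacent cusps]\label{lem:three}
Let $\X$ be centered, and let $z\in B_\beta\subset Z_Q$. There are cusps $V_{P_1},V_{P_2},V_{P_3}$ with $P\cap P_i=Q$ such that the sets $E(P_i)$ lie in three different components of $Z_Q-\{z\}$.
\end{lemma}

\begin{proof}
Fix the coordinates labelled by $Q$ and follow the three descending segments from $z$. We get points of $V_Q$ whose $Z_Q$-coordinates $e_1,e_2,e_3$ lie in different components of $Z_Q-\{z\}$. They are represented by surfaces on which $\beta$ has length $\epsilon_0$ and the curves of $Q$ have length at most $\epsilon_0$.

On such a surface there is a curve of uniformly bounded length which crosses $\beta$ and is disjoint from $Q$. Indeed, in the pants bordering $\beta$, the shortest essential arcs with ends on $\beta$ have bounded length, by continuity as the other boundary lengths range over $[0,\epsilon_0]$. Join these arcs along $\beta$.

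Replacing $\beta$ by this curve defines $P_i$. By Lemma \ref{lem:dense}, $e_i$ is in the closure of $E(P_i)$. Since $V_{P_i}$ is disjoint from $V_P$, \eqref{eq:panel} shows that $z\notin E(P_i)$. So $E(P_i)$ lies in the component containing $e_i$.
\end{proof}

\section{Action on the cusps}\label{sec:action}

Throughout this section, $\omega_n\colon\T(S)\to\T(S')$ are proper mappings with $\df_\eta(\omega_n)\to0$, and $\omega'_n$ are given by Proposition \ref{prop:inverse}. The roles of $\omega_n$ and $\omega'_n$ are symmetric.

\subsection{Limit mappings}
Choose $\delta_n\to0$ and $R_n\ge n$ so that, for points of norm at least $R_n$, both $\omega_n$ and $\omega'_n$ satisfy \eqref{eq:control} with $\delta=\delta_n$, and
\begin{equation}\label{eq:inverse}
\theta(\omega'_n\omega_nx,x)\le\delta_n,\qquad\theta(\omega_n\omega'_ny,y)\le\delta_n.
\end{equation}
Then choose $\rho_n\ge nR_n$ so that both mappings send points of norm at least $\rho_n$ to points of norm at least $nR_n$.

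\begin{lemma}[Limit homeomorphisms]\label{lem:limit}
Let $x_n\in\T(S)$ satisfy $s_n:=|x_n|\ge\rho_n$, and put $s'_n=|\omega_nx_n|$. Let $\X,\X'$ be the centered cones with scales $s_n,s'_n$. Let $W,W'$ be the components of $\X-\{o\}$ and $\X'-\{o'\}$ containing $(x_n)$ and $(\omega_nx_n)$. Then $(y_n)\mapsto(\omega_ny_n)$ defines a homeomorphism $h\colon W\to W'$, whose inverse is induced by the $\omega'_n$.
\end{lemma}

\begin{proof}
Any representative of a point of either punctured cone has norm at least $R_n$ for almost every $n$. Take $\lambda>0$ with $\eta(\lambda)<1/3$. If $y,z\in\X-\{o\}$ and $\theta(y,z)<\lambda$, then $|\omega_ny_n|/|\omega_nz_n|\in[1/2,2]$ for almost every $n$, by \eqref{eq:control} and \eqref{eq:ratio}. So the condition
$$
0<\lim|\omega_ny_n|/s'_n<\infty
$$
is independent of the representative, and defines an open and closed subset of $\X-\{o\}$. It holds at $(x_n)$, hence on $W$.

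In the limit, \eqref{eq:control} becomes $\theta(hy,hz)\le\eta(\theta(y,z))$. Hence $h$ is well defined and continuous, and $h(W)\subset W'$. Since $|\omega'_n\omega_nx_n|/s_n\to1$, the $\omega'_n$ likewise induce a continuous map $W'\to W$. It is inverse to $h$ by \eqref{eq:inverse}.
\end{proof}

At this stage nothing is known about the ratio $s'_n/s_n$.

\subsection{Induced isomorphism}
We first show that the correspondence of cusps does not depend on the scale or on the component.

\begin{lemma}[Action on pants decompositions]\label{lem:pants}
For almost every $n$ there is a map $\omega_{n*}$ from the pants decompositions of $S$ to those of $S'$ such that $\omega_n$ sends a tail of every vertical ray in $\Thin(P)$ into $\Thin(\omega_{n*}P)$. If $s_n\ge n\rho_n$ in Lemma \ref{lem:limit}, then every cusp $V_P\subset W$ satisfies $h(V_P)=V'_{P'}$ with $P'=(\omega_{n*}P_n)$.
\end{lemma}

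\begin{proof}
For a pants decomposition $P$ of $S$ and $\kappa>0$, let
$$
D_n(P,\kappa)=\{x\mid |x|\ge\rho_n,\ \tau_\alpha(x)\ge\kappa|x|\text{ for all }\alpha\in P\}.
$$
Fix $\kappa$. We claim that for almost every $n$, for all $P$ and all $x\in D_n(P,\kappa)$, the set $\omega_n(B(x,1))$ lies in $\Thin(P')$ for some pants decomposition $P'$.

Otherwise, choose counterexamples $P_n,x_n$ and apply Lemma \ref{lem:limit}. The point $x=(x_n)$ lies in a cusp, so $h(x)$ lies in a cusp $V'_{P'}$ by Proposition \ref{prop:cusps}. Choose $y_n\in B(x_n,1)$ with $\omega_ny_n\notin\Thin(P'_n)$. Since $(y_n)$ also represents $x$, this is a contradiction.

By the claim, the decomposition $P'$ with $\omega_nx\in\Thin(P')$ is constant on each path component of $D_n(P,\kappa)$. By \eqref{eq:vertical} and the remarks following it, all vertical rays in $\Thin(P)$ have tails in one path component of $D_n(P,1/2)$. This defines $\omega_{n*}P$.

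Now let $s_n\ge n\rho_n$ and $y\in V_P\subset W$. Choose $\kappa\in(0,1/2]$ with $\tau_\alpha(y_n)\ge2\kappa|y_n|$ for all $\alpha\in P_n$ and almost every $n$. By \eqref{eq:vertical}, for almost every $n$ and all $t\ge0$,
$$
\tau_\alpha(y_n(t))\ge2\kappa|y_n|+t\ge\kappa|y_n(t)|,
\qquad
|y_n(t)|\ge2\kappa|y_n|\ge\rho_n.
$$
So the whole vertical ray from $y_n$ lies in $D_n(P_n,\kappa)$. Hence $\omega_ny_n\in\Thin(\omega_{n*}P_n)$, which identifies the cusp containing $h(y)$.
\end{proof}

\begin{proposition}[Induced isomorphism]\label{prop:iso}
For almost every $n$, the map $\omega_{n*}$ is induced by a homeomorphism $S\to S'$.
\end{proposition}

\begin{proof}
For each pants decomposition $P$ of $S$ and each $\beta\in P$, fix an adjacent decomposition $P^\beta$ not containing $\beta$. Put $\pi^n_P(\beta)=\omega_{n*}P-\omega_{n*}P^\beta$. We claim that for almost every $n$ the following hold for all adjacent $P,P_1$.
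\begin{enumerate}
\item Each $\pi^n_P(\beta)$ is a single curve, and $\pi^n_P\colon P\to\omega_{n*}P$ is a bijection.
\item $\pi^n_P=\pi^n_{P_1}$ on $P\cap P_1$.
\item $\omega'_{n*}\omega_{n*}P=P$.
\end{enumerate}

Otherwise, choose counterexamples $P_n,P_{1,n}$. Consider these two decompositions together with their finitely many chosen neighbors. Take $x_n$ so far along a vertical ray in $\Thin(P_n)$ that $s_n,s'_n\ge n\rho_n$, that $x_n\in D_n(P_n,1/2)$, and that the thin parts of all these decompositions meet $B(x_0,s_n)$. By Lemma \ref{lem:dense}, all of them define cusps in $\X$. By adjacency, these cusps lie in the component $W$ of $(x_n)$. Lemma \ref{lem:pants} and Proposition \ref{prop:cusps} identify $(\pi^n_{P_n})$ with $\pi_P$ and $(\pi^n_{P_{1,n}})$ with $\pi_{P_1}$, and give (1) and (2). Lemma \ref{lem:pants} applied to $h$ and $h^{-1}$ gives (3). This contradiction proves the claim.

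Any two pants decompositions containing a curve $\alpha$ are joined by a chain of adjacent ones containing $\alpha$. This is the connectivity of the pants graph \cite{HT}, applied to the components of $S-\alpha$. So by (2), $\varphi_n(\alpha)=\pi^n_P(\alpha)$ does not depend on $P\ni\alpha$. By (1), $\varphi_n$ maps each $P$ bijectively onto $\omega_{n*}P$, and is therefore simplicial.

Define $\varphi'_n$ in the same way from $\omega'_n$. By (3), $\varphi'_n\varphi_n$ preserves every pants decomposition, hence every curve. By symmetry so does $\varphi_n\varphi'_n$. Thus $\varphi_n$ is an isomorphism, and Theorem \ref{thm:IKL} applies.
\end{proof}

\section{Rigidity of sublinearly conservative mappings}\label{sec:rigidity}

We shall use the following elementary fact. A continuous injection between $\mathbb R$-trees maps arcs to arcs, and therefore preserves the median of any three points.

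\subsection{Proof of Theorem \ref{thm:B}}
Suppose the theorem fails for some $\eta$ and $\varepsilon$. There are only finitely many types of $S'$. So for one of them there are proper mappings $\omega_n$ with $\df_\eta(\omega_n)\to0$, none of which satisfies $\Delta(\omega_n,\Phi)<\varepsilon$ for an isometry $\Phi$.

Let $\Phi_n$ be the isometry induced by the homeomorphism in Proposition \ref{prop:iso}. Replace $\omega_n$ by $\Phi_n^{-1}\omega_n$ and $\omega'_n$ by $\omega'_n\Phi_n$, and choose $R_n$ and $\rho_n$ anew. We may then assume that $S'=S$, that $\omega_{n*}$ is the identity, and that $\Delta(\omega_n,{\rm id})\ge\varepsilon$. Choose $x_n$ with
\begin{equation}\label{eq:moved}
s_n=|x_n|\ge n\rho_n,\qquad d(\omega_nx_n,x_n)\ge\varepsilon s_n/2.
\end{equation}
Let $h\colon W\to W'$ be given by Lemma \ref{lem:limit}. By Lemma \ref{lem:pants},
\begin{equation}\label{eq:same}
h(V_P)=V'_P\quad\text{for every cusp }V_P\subset W,
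\end{equation}
and these are all the cusps in $W'$. By Lemma \ref{lem:dense}, the cusps in $W$ have dense union.

\medskip
\noindent{\bf Step 1: the two scales are comparable.}
Suppose $\lim s'_n/s_n=0$. Fix a cusp $V_P\subset W$ and $\beta\in P$, and use the chart \eqref{eq:panel} in $\X$. Since $V'_P\ne\emptyset$, there are $y_n\in\Thin(P_n)$ with $|y_n|=O(s'_n)=o(s_n)$. By Theorem \ref{thm:product}, their coordinates in the component of $S-Q$ of complexity $1$ define a point $z_*\in Z_Q$.

Let $V_{P_1}$ be any cusp with $P_1\supset Q$. It lies in $W$, so $V'_{P_1}\ne\emptyset$ by \eqref{eq:same}. Hence there are $w_n\in\Thin(P_{1,n})$ with $|w_n|=o(s_n)$. For $a>0$, the sequence $w_n(as_n)$ on the vertical rays represents a point of $V_{P_1}$. Both $w_n(as_n)$ and $y_n$ lie in $\Thin(Q_n)$, at distance at most $as_n+o(s_n)$. By Theorem \ref{thm:product}, $E(P_1)$ has a point within $a$ of $z_*$.

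Thus $z_*$ is in the closure of every $E(P_1)$. This contradicts Lemma \ref{lem:three} for any $z\in B_\beta-\{z_*\}$. Exchanging $\X$ and $\X'$ excludes $\lim s'_n/s_n=\infty$.

\medskip
\noindent{\bf Step 2: the limit mapping is the identity.}
By Step 1 we can rescale $\X'$ and identify it with $\X$. Then $h$ is still induced by the $\omega_n$, and it maps each cusp in $W$ onto itself.

Let $y\in V_P\subset W$ and $\beta\in P$, and let $z\in B_\beta$ be the corresponding coordinate of $y$. Take $P_1,P_2,P_3$ from Lemma \ref{lem:three}. By Proposition \ref{prop:cusps}, $Q'=P\cap P_1=Q$, and $h|_{V_Q}$ is a product map with a factor $g\colon Z_Q\to Z_Q$. This continuous injection preserves each $E(P_i)$. Any three points, one from each $E(P_i)$, have median $z$. So $g(z)=z$.

This holds for all $\beta\in P$, so $h(y)=y$. By density and continuity, $h$ is the identity on $W$. In particular $\lim d(\omega_nx_n,x_n)/s_n=0$, contrary to \eqref{eq:moved}. \qed

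\subsection{Proof of Theorem \ref{thm:A}}
A mapping sublinearly close to an isometry is sublinearly conservative by the triangle inequality. Conversely, let $\omega$ be sublinearly conservative. By Proposition \ref{prop:defect} and Theorem \ref{thm:B}, for each $\varepsilon>0$ there is an isometry $\Phi_\varepsilon$ with $\Delta(\omega,\Phi_\varepsilon)<\varepsilon$. By Lemma \ref{lem:unique}, such an isometry is unique and independent of $\varepsilon$ when $\varepsilon<1/2$. It is therefore sublinearly close to $\omega$. \qed

\subsection{Embeddings with unbounded error}
For Theorem \ref{thm:C} we need cones which are not centered.

\begin{proposition}[Bounded displacement]\label{prop:displacement}
Let $\X$ be any asymptotic cone of $\T(S)$. A homeomorphism $h$ of $\X$ with $D=\sup_x d(hx,x)<\infty$ is the identity.
\end{proposition}

\begin{proof}
Suppose first that $y$ and $h(y)$ lie in the same cusp $V_P$. Let $\beta\in P$ and $Q=P-\{\beta\}$. By Lemma \ref{lem:leaf}, $h(L_\beta(y))\subset L_\gamma(h(y))$ for some $\gamma\in P$. If $\gamma\ne\beta$, then in the isometric chart of $V_{P-\{\gamma\}}$ the $B_\beta$-coordinate is constant on $L_\gamma(h(y))$ and unbounded on $L_\beta(y)\cap V_P$. This contradicts $D<\infty$. So $\gamma=\beta$.

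Hence $h|_{L_\beta(y)}$ gives a continuous injection $g\colon Z_Q\to Z_Q$ moving points by at most $D$. For $z\in Z_Q$, take three points at distance greater than $D$ from $z$ in different components of $Z_Q-\{z\}$. Their images lie in the same components, so $g(z)=z$. Since $\beta$ was arbitrary, $h(y)=y$, and $h$ fixes every leaf through $y$ pointwise.

Every cusp $V_P$ contains a point $y$ with $t_\alpha(y)>D$ for all $\alpha\in P$, and then $h(y)\in V_P$. Starting from $y$ and changing one coordinate at a time, we see that $h$ fixes $V_P$ pointwise. Lemma \ref{lem:dense} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose the theorem fails for some $K$. For each $n$, take a $(K,u_n)$-embedding $\omega_n$ which is a counterexample for $\delta=1/n$ and $C=n$. By Proposition \ref{prop:Ku} and Theorem \ref{thm:B}, after composing with isometries we may assume for large $n$ that $S'=S$ and $\Delta(\omega_n,{\rm id})<\varepsilon_n$, where $\varepsilon_n\to0$.

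Put $f_n(x)=d(\omega_nx,x)$ and $N_n=1/(16\varepsilon_n)$. Choose $y_n$ so far out that
$$
f_n(y_n)>n\,u_n(|y_n|),\qquad f_n\le2\varepsilon_n|y_n|\ \text{ on }B(y_n,|y_n|/2).
$$
We use the usual point selection argument. Start at $x=y_n$. As long as $B(x,N_nf_n(x))$ contains a point where $f_n>2f_n(x)$, move to such a point. By induction, the current point satisfies
$$
d(y_n,x)\le N_nf_n(x)\le|y_n|/8.
$$
Since $f_n$ is bounded there, the process stops at a point $x_n$. Put $s_n=f_n(x_n)$, so that $s_n>n\,u_n(|y_n|)\ge n$. On $B(x_n,N_ns_n)$ we have $f_n\le2s_n$, and the additive error of $\omega_n$ is at most
$$
u_n(4|y_n|)\le K^2u_n(|y_n|)\le K^2s_n/n.
$$

Let $\X$ be the cone with base points $x_n$ and scales $s_n$. Since $N_n\to\infty$, the $\omega_n$ induce a $K$-bi-Lipschitz embedding $h\colon\X\to\X$. It moves every point by at most $2$, and the base point by exactly $1$. Apply Lemma \ref{lem:domain} with $r=s_n$, $a=K+K^2s_n/n$ and $b=s_n/(2K)$. It shows that $h(\X)$ contains the open ball of radius $1/(4K)$ about each of its points. Since $\X$ is connected, $h$ is onto. This contradicts Proposition \ref{prop:displacement}.
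\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:group} and \ref{cor:sparse}]
If $\omega_i$ is sublinearly close to an isometry $\Phi_i$ for $i=1,2$, then $\omega_1\omega_2$ is sublinearly close to $\Phi_1\Phi_2$. So Corollary \ref{cor:group} follows from Theorem \ref{thm:A} and \S\ref{sec:comparison}. For Corollary \ref{cor:sparse}, precompose $\omega$ with a retraction $\T(S)\to A$, not necessarily continuous, which moves each $x$ by at most $2u(|x|)$. The result is a $(K',cu)$-embedding for some constants $K'$ and $c$, and Theorem \ref{thm:C} applies.
\end{proof}

\section{Appendix}

The following is a version for open embeddings of the topological splitting theorem for products of trees in \cite{KL,KKL}; compare also \cite{Bow}. Our trees need not be complete, so we include a proof.

\begin{theorem}[Products of trees]\label{thm:trees}
Let $X=\prod_{i=1}^mA_i$ and $X'=\prod_{i=1}^mA'_i$ be products of bushy $\mathbb R$-trees, and let $h\colon X\to X'$ be an open embedding. There are a permutation $\pi$ and continuous injections $h_i\colon A_i\to A'_{\pi(i)}$ such that $h(x)_{\pi(i)}=h_i(x_i)$.
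\end{theorem}

\begin{proof}
A \emph{cube} is a product $J=\prod J_i$ of $m$ compact arcs. Its boundary $\partial J$ consists of the points having some coordinate at an endpoint. A \emph{$k$-corner} at $x$ is a product in which $k$ factors are arcs with endpoint $x_i$ and the others are the points $x_i$. Its germ at $x$ depends only on the components of $A_i-\{x_i\}$ which the arcs enter. A germ is \emph{polyhedral} if it is a finite union of germs of corners. Polyhedral germs are closed under finite unions and intersections.

\medskip
\noindent{\bf Step 1: if $x\in J-\partial J$, the germ of $h(J)$ at $x'=h(x)$ is polyhedral.}
Choose small closed balls $N_i\subsetneq A'_i$ about $x'_i$ such that $N=\prod N_i$ misses $h(\partial J)$. Let $c=h_*[J]\in H_m(X',X'-N)$, and for $y\in N$ let $c_y$ be its image in $H_m(X',X'-\{y\})$. The local class of $J$ at a point of $J-\partial J$ is a product of non-zero classes, and $h$ induces isomorphisms on local homology. Hence
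$$
h(J)\cap N=\{y\in N\mid c_y\ne0\}.
$$
By the K\"unneth formula and the contractibility of trees,
$$
H_m(X',X'-N)=\bigotimes_iH_1(A'_i,A'_i-N_i)=\bigotimes_i\tilde H_0(A'_i-N_i).
$$
The $i$-th factor is spanned by arcs with endpoints outside $N_i$. So $c$ is a finite sum $\sum_l[J^l]$ of classes of cubes whose boundaries miss $N$.

The group $H_m(X',X'-\{y\})$ embeds in $\bigotimes_iH_0(A'_i-\{y_i\})$, which has the germs of $m$-corners at $y$ as a basis. The local class of $J^l$ is the sum of the germs which it contains. Thus $c_y\ne0$ if and only if some germ of an $m$-corner at $y$ lies in an odd number of the $J^l$. Near $x'$, each $J^l$ is empty or a union of $m$-corners in one product of finite stars centered at $x'$. Therefore the germ of $h(J)$ is the union of those corners which lie in an odd number of the $J^l$.

\medskip
\noindent{\bf Step 2: $h$ sends germs of $k$-corners to germs of $k$-corners.}
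Since the trees are bushy, every germ of a corner at $x$ is the intersection of the germs of two cubes $J$ with $x\in J-\partial J$. By Step 1, $h$ preserves polyhedral germs. So does $h^{-1}$, by Step 1 on a small product neighborhood of $x'$. Hence $h$ induces an isomorphism between the lattices of polyhedral germs. The germs of corners are the elements which are not unions of two smaller ones, and a $k$-corner contains exactly $2^k$ of them. This proves the assertion.

Two distinct germs of $1$-corners belong to different factors exactly when they lie in a common corner. So there is a permutation $\pi_x$ such that $h$ sends the germs of $1$-corners at $x$ in the $i$-th factor to germs in the $\pi_x(i)$-th factor.

\medskip
\noindent{\bf Step 3: $\pi_x$ is constant.}
Let $e$ be a short $1$-corner at $x$ in the $i$-th factor, and let $j\ne i$. Take a small $2$-corner with side $e$ and other side in the $j$-th factor. By Step 2, $h$ maps it into a $2$-corner in the factors $\pi_x(i)$ and $\pi_x(j)$, and maps $e$ into the $\pi_x(i)$-side. For $y\in e$ near $x$, it follows that $\pi_y(i)=\pi_x(i)$, and then that $\pi_y(j)=\pi_x(j)$. Thus $\pi_x$ is locally constant along arcs in which one coordinate varies. Any two points of $X$ are joined by a chain of such arcs, so $\pi_x$ is a constant $\pi$.

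Along an arc in the $i$-th factor, every coordinate of $h$ other than the $\pi(i)$-th is locally constant, hence constant. So $h(x)_{\pi(i)}$ depends only on $x_i$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bow} B.~H. Bowditch, \emph{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. 9 (2016), 985--1020.

\bibitem{Cor} Y. Cornulier, \emph{On sublinear bilipschitz equivalence of groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 1201--1242.

\bibitem{DS} A.~N. Dranishnikov and J. Smith, \emph{On asymptotic Assouad--Nagata dimension}, Topology Appl. 154 (2007), 934--952.

\bibitem{EMR} A. Eskin, H. Masur and K. Rafi, \emph{Rigidity of Teichm\"uller space}, Geom. Topol. 22 (2018), 4259--4306.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Gra} I. Grayevsky, \emph{Sublinear rigidity of lattices in semisimple Lie groups}, arXiv:2301.05086.

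\bibitem{Gru} G. Gr\"utzner, \emph{Asymptotic-M\"obius maps}, arXiv:2601.07702.

\bibitem{HT} A. Hatcher and W. Thurston, \emph{A presentation for the mapping class group of a closed orientable surface}, Topology 19 (1980), 221--237.

\bibitem{Iva} N.~V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices 1997, 651--666.

\bibitem{Iva2} N.~V. Ivanov, \emph{Isometries of Teichm\"uller spaces from the point of view of Mostow rigidity}, in: Topology, ergodic theory, real algebraic geometry, Amer. Math. Soc. Transl. Ser. 2, vol. 202, 2001, 131--149.

\bibitem{KKL} M. Kapovich, B. Kleiner and B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998), 1193--1211.

\bibitem{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.

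\bibitem{Kor} M. Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999), 85--111.

\bibitem{LYZ} Z. Li, R. Yu and T. Zheng, \emph{Quasi-isometric rigidity for random subsets in products of trees}, arXiv:2606.05089.

\bibitem{Luo} F. Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000), 283--298.

\bibitem{Min1} Y.~N. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996), 249--286.

\bibitem{Min2} Y.~N. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996), 121--136.

\bibitem{Miy} H. Miyachi, \emph{Geometry of the Gromov product: Geometry at infinity of Teichm\"uller space}, arXiv:1306.1424.

\bibitem{Pal} G. Pallier, \emph{Large-scale sublinearly Lipschitz geometry of hyperbolic spaces}, arXiv:1801.05163.

\end{thebibliography}

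\end{document}
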